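\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Obstacles without corners and a single far-field pattern]{On the unique recovery of penetrable and conductive obstacles without corners by a single far-field measurement}
\author{Claude}
\date{Autonomous unpublished manuscript}

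\begin{abstract}
We study Schiffer's problem for penetrable and conductive obstacles, which asks whether the far-field pattern of one plane wave at one frequency determines the scatterer. The known positive answers rely on a corner or another singularity of the boundary. We prove uniqueness theorems that need no singularity. First, a convex homogeneous penetrable obstacle that is small relative to the wavelength is determined by one far-field pattern. The same holds for star-shaped obstacles with a common centre and for separated collections of convex bodies, and the size condition is explicit in three dimensions. Second, the refractive index need not be known: it is determined together with the shape by the same measurement. Third, at an arbitrary frequency, a star-shaped obstacle is locally determined under two nondegeneracy conditions. Finally, at low frequency one far-field pattern determines a smooth uniformly convex conductive obstacle together with its surface conductivity. The first and third results are penetrable counterparts of the theorems of Colton--Sleeman and Stefanov--Uhlmann for sound-soft obstacles. The proofs combine Novikov's argument from inverse potential theory with Kato's inequality for measures.
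\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded Lipschitz open set in $\R^n$, $n=2,3$, with connected complement. Let the contrast $V$ be a complex constant on each component of $\Omega$, and let $\eta\in\C$, where $\im V\ge0$ and $\im\eta\ge0$. For $k>0$ and $d\in\Sph$, consider the scattering problem
\begin{equation}\label{eq:model}
\begin{cases}
\Delta u+k^2(1+V)u=0 & \text{in }\Omega,\\[3pt]
\Delta u+k^2u=0 & \text{in }\R^n\setminus\overline\Omega,\\[3pt]
u^+=u^-,\quad \partial_\nu u^++\eta u^+=\partial_\nu u^- & \text{on }\partial\Omega,\\[3pt]
u=e^{ikx\cdot d}+u^s,\quad |x|^{(n-1)/2}(\partial_{|x|}u^s-iku^s)\to0 & \text{as }|x|\to\infty .
\end{cases}
\end{equation}
Here $\nu$ is the exterior unit normal, and $\pm$ indicate traces from outside and inside. We speak of a \emph{penetrable} obstacle if $\eta=0$ and of a \emph{conductive} obstacle if $\eta\ne0$. The problem is well posed \cite{Bon,CK}. The far-field pattern $u^\infty$ is the coefficient of $e^{ik|x|}|x|^{(1-n)/2}$ in the expansion of $u^s$ at infinity. Schiffer's problem asks whether $u^\infty$, for a single pair $(k,d)$, determines $\Omega$.

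For sound-soft obstacles there are three classical positive answers. Colton and Sleeman \cite{CS} proved uniqueness for obstacles that are small relative to the wavelength; see also \cite{Gin}. Stefanov and Uhlmann \cite{SU} proved local uniqueness at every frequency. Polyhedral obstacles were treated in \cite{AR,CY,LZ}. Recent work on the problem is discussed in \cite{LLO}. The first two theorems rest on the fact that the total field is a Dirichlet eigenfunction in the region between two obstacles with the same data. This argument is unavailable when the wave enters the obstacle.

For \eqref{eq:model}, the shape is determined if all incident directions are used \cite{Bon,IsaT}. With one direction, progress has come from the discovery that corners scatter \cite{BPS}. Convex polygons and polyhedra are determined by one far-field pattern \cite{HSV,EH}, and so are certain piecewise constant media built from them \cite{BL}. Diao, Cao and Liu \cite{DCL} extended this approach to conductive obstacles. They showed that conductive transmission eigenfunctions vanish at corners, and deduced that one measurement determines a convex polygon and, when $V$ is known, its constant surface parameter. They assume that the total field has no zeros, and verify this for small $k$. Piecewise conductive media and more general corners are treated in \cite{CDL,DFL}. Points of large curvature were studied in \cite{BLcurv}, and general singular boundary points in \cite{CV,SS}; see the survey \cite{CVsurvey}.

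All these arguments are local. They find a point of $\partial\Omega$ across which the exterior field cannot be continued. If $\partial\Omega$ is real analytic, there is no such point. To our knowledge, it has remained open whether one far-field pattern determines a smooth convex penetrable obstacle, even for small $k$ and known $V$.

We answer this question for obstacles that are small relative to the wavelength. In $\R^3$, two convex penetrable obstacles with the same contrast $V\ne0$ and diameters at most $R$ coincide if they have the same far-field pattern and
\begin{equation}\label{eq:intro}
(kR)^2(1+|V|)\le\tfrac16 .
\end{equation}
Nothing is assumed about their position, smoothness or eccentricity. This is a special case of Theorem~\ref{th:known}, which also covers the plane, star-shaped obstacles, collections of convex bodies, and thin obstacles that are many wavelengths long. Theorem~\ref{th:unknown} shows that the contrast can be recovered at the same time, even if it differs from one component to another. Previously this was known for a given support \cite{HLL} or in the presence of corners. Theorem~\ref{th:local} gives local uniqueness at an arbitrary frequency, provided that the total field has no zero on the boundary and an interior Dirichlet eigenvalue is avoided. Theorem~\ref{th:cond} treats the conductive model of \cite{DCL}, and recovers a smooth uniformly convex obstacle together with its surface conductivity. Our global theorems all require a size condition. We do not know whether it can be removed for convex obstacles.

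Our starting point is inverse potential theory. As $k\to0$, the problem formally becomes that of finding a body from its exterior Newtonian potential. Novikov \cite{Nov} proved uniqueness for that problem among star-shaped bodies of known constant density, using the operator $x\cdot\nabla$ and the maximum principle. See \cite{Isa} for variable densities, \cite{GS} for a stronger result on convex bodies, and \cite{Sha} for surface layers. The related inverse problem for $-\Delta u+\chi_\Omega u=0$ is studied in \cite{HR,KY}. A limiting argument does not give uniqueness at any fixed $k>0$, because two obstacles with the same data could approach each other as $k\to0$. Moreover, the density is now the total field, which is complex and depends on the unknown obstacle. We therefore recast Novikov's argument as an $L^1$ inequality, by means of Kato's inequality, in which both the gain and all the errors are proportional to the volume of the symmetric difference.

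When the contrast is unknown, the limiting problem is itself not uniquely solvable: concentric balls of equal mass have the same exterior potential. We show that the oscillation of the plane wave supplies one more moment, and that a one-sided version of the $L^1$ inequality makes this moment decisive. The special role of plane waves in non-scattering problems has been exploited by other means in \cite{HV}. For a conductive obstacle the extra equation comes from the balance of energy.

Section~\ref{sec:2} contains the basic inequalities. Penetrable obstacles with known and with unknown refractive index are treated in Sections~\ref{sec:3} and~\ref{sec:4}, and conductive obstacles in Section~\ref{sec:5}.

\section{Kato's inequality and star-shaped obstacles}\label{sec:2}

We write $B_R$ for the ball of radius $R$ about the origin, $\chi_D$ and $|D|$ for the indicator function and the volume of $D$, and $\|\cdot\|_1$ for the norm of $L^1(\R^n)$. For a measure $\lambda$, we denote its variation by $|\lambda|$ and the total mass of $|\lambda|$ by $\|\lambda\|$. Positive and negative parts are denoted by the subscripts $\pm$.

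The first lemma is a form of Kato's inequality \cite{Kato,BP}. What matters here is that mass lying on the zero set is counted with a favourable sign.

\begin{lemma}\label{lem:kato}
Let $Z:\R^n\to\C$ be continuous with compact support, suppose that $\Delta Z=\lambda$ is a measure, and let $N=\{Z=0\}$. Let $\psi$ be continuous and nonnegative near the support of $Z$, and suppose that $\Delta\psi$ is a measure there. Then
\begin{equation}\label{eq:kato}
\int_N\psi\rmd|\lambda|-\int_{\R^n\setminus N}\psi\rmd|\lambda|\le\int|Z|\,\Delta\psi .
\end{equation}
If $Z$ is real, then also
\begin{equation}\label{eq:kato+}
\int_N\psi\rmd\lambda_+-\int_{\R^n\setminus N}\psi\rmd\lambda_-\le\int Z_+\,\Delta\psi .
\end{equation}
\end{lemma}

\begin{proof}
Let $F:\C\to\R$ be smooth and convex, and regard $\nabla F$ as a complex number. Then $\Delta F(Z)\ge\re(\overline{\nabla F(Z)}\,\lambda)$. For smooth $Z$ this is the chain rule. The general case follows by mollification, since the mollified functions converge uniformly and their Laplacians converge weakly with bounded mass.

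Take $F(z)=(|z+\epsilon a|^2+\epsilon^2)^{1/2}$ with $a\in\C$, and let $\epsilon\to0$. We obtain
\[
\Delta|Z|\ge\re(\overline b\,\lambda)\,\chi_N-|\lambda|\,\chi_{\R^n\setminus N},\qquad b=a(1+|a|^2)^{-1/2}.
\]
In particular $\Delta|Z|$ is a measure. Letting $b$ run over a countable dense subset of the unit disc, we get $\Delta|Z|\ge|\lambda|$ on $N$. Mollifying $\psi$ shows that $\int\psi\,\Delta|Z|=\int|Z|\,\Delta\psi$, and \eqref{eq:kato} follows. Adding the identity $\int\psi\rmd\lambda=\int Z\,\Delta\psi$ and dividing by two gives \eqref{eq:kato+}.
\end{proof}

If $\lambda=\lambda^0+e$, we may replace $\lambda$ by $\lambda^0$ on the left of \eqref{eq:kato} and \eqref{eq:kato+}, at the cost of adding $\int\psi\rmd|e|$ on the right. We shall always use the lemma in this way.

A bounded Lipschitz open set $D$ is called \emph{star-shaped about $x_0$} if $\overline D$ contains the segment from $x_0$ to each of its points. We allow $x_0\in\partial D$ and $D=\emptyset$. When $x_0=0$, let $r_D(\omega)=\max\{t\ge0: t\omega\in\overline D\}$ for $\omega\in\Sph$, with $r_\emptyset=0$. Define a positive measure $\mu_D$ by
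\[
\int f\rmd\mu_D=\int_{\Sph}f(r_D(\omega)\omega)\,r_D(\omega)^n\rmd\omega .
\]
Since $t^{n-1}\dv(xf)=\partial_t(t^nf)$ in polar coordinates, we have $x\cdot\nabla\chi_D=-\mu_D$. The next lemma is a weighted version of Novikov's argument.

\begin{lemma}\label{lem:novikov}
Let $D_1,D_2$ be star-shaped about the origin, and put $K=\overline{D_1}\cup\overline{D_2}$ and $\mu_j=\mu_{D_j}$. Let $Z$ be continuous and vanish outside $K$, and suppose that
\[
\Delta Z=f_1\mu_1-f_2\mu_2+e,
\]
where $f_1,f_2\in C^1(\R^n)$ and $e$ is a measure. Let $\psi$ be smooth and nonnegative near $K$.
\begin{itemize}
\item[(a)] If $f_1=f_2$ on $\partial K$, then
\[
\int_{D_1\setminus D_2}\dv(x\psi|f_2|)\rmd x+\int_{D_2\setminus D_1}\dv(x\psi|f_1|)\rmd x\le\int|Z|\,\Delta\psi\rmd x+\int\psi\rmd|e| .
\]
\item[(b)] If $Z$ is real, $f_1,f_2\ge0$ on $K$, and $f_1\ge f_2$ on $\partial K$, then
\[
\int_{D_1\setminus D_2}\dv(x\psi f_2)\rmd x\le\int Z_+\,\Delta\psi\rmd x+\int\psi\rmd|e| .
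\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $r_j=r_{D_j}$ and $\lambda^0=f_1\mu_1-f_2\mu_2$. On each ray, the outer point $\max(r_1,r_2)\,\omega$ belongs to $\partial K$, and so $Z$ vanishes there.

(a) The directions with $r_1=r_2$ contribute nothing to $\lambda^0$. In the directions with $r_1>r_2$, the measures $\mu_1$ and $\mu_2$ are mutually singular, and $\mu_1$ is carried by $\partial K$, where $Z=0$ and $f_1=f_2$. These directions therefore contribute to the left side of \eqref{eq:kato} at least
\[
\int_{\{r_1>r_2\}}\Big[t^n(\psi|f_2|)(t\omega)\Big]_{t=r_2(\omega)}^{t=r_1(\omega)}\rmd\omega=\int_{D_1\setminus D_2}\dv(x\psi|f_2|)\rmd x .
\]
The directions with $r_2>r_1$ give the other integral.

(b) We use \eqref{eq:kato+}. In the directions with $r_1\le r_2$, the negative part of $\lambda^0$ is carried by $\partial K$, so their contribution is nonnegative. The directions with $r_1>r_2$ are treated as in (a), using $f_1\ge f_2$ at the outer point.
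\end{proof}

In the remainder of this section $\eta=0$. It is convenient to remove the incident phase. Let $\Phi$ be the outgoing fundamental solution of $-\Delta-k^2$, and set
\[
\varphi=e^{-ikx\cdot d}u,\qquad \Phi_d=e^{-ikx\cdot d}\Phi,\qquad L=\Delta+2ik\,d\cdot\nabla .
\]
Then $\Phi_d$ is a fundamental solution of $-L$, the function $\varphi$ belongs to $C^1(\R^n)$, and
\begin{equation}\label{eq:LS}
L\varphi=-k^2V\chi_\Omega\varphi,\qquad \varphi=1+k^2\,\Phi_d*(V\chi_\Omega\varphi).
\end{equation}

\begin{lemma}\label{lem:forward}
Let $|E|\le|B_\rho|$ and $k\rho\le1$. Then
\begin{equation}\label{eq:alpha}
\int_E|\Phi_d|\rmd x\le\alpha_0,\qquad \int_E|\nabla\Phi_d|\rmd x\le\alpha_1,
\end{equation}
where, with an absolute constant $C$,
\[
(\alpha_0,\alpha_1)=\begin{cases}\big(\rho^2/2,\ \rho(1+k\rho)\big),& n=3,\\[3pt]
\big(C\rho^2(1+|\log k\rho|),\ C\rho\big),& n=2 .\end{cases}
\]
Suppose moreover that $|\Omega|\le|B_\rho|$, $k^2|V|\le\beta$ and $\beta\alpha_0<1$. With $A=(1-\beta\alpha_0)^{-1}$, we have
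\begin{equation}\label{eq:phi}
|\varphi-1|\le A-1,\qquad|\nabla\varphi|\le\beta A\alpha_1\qquad\text{in }\R^n .
\end{equation}
\end{lemma}

\begin{proof}
Let $r=|x|$. If $n=3$, then $|\Phi_d|=(4\pi r)^{-1}$ and $|\nabla\Phi_d|\le(4\pi r)^{-1}(r^{-1}+2k)$. If $n=2$, the standard bounds for Hankel functions give $|\Phi_d|\le C(1+\log_+(1/kr))$ and $|\nabla\Phi_d|\le C(r^{-1}+k)$. These majorants are nonincreasing in $r$, so their integrals over $E$ do not exceed those over $B_\rho$. This proves \eqref{eq:alpha}. The integral equation in \eqref{eq:LS} now gives $|\varphi|\le A$, and then \eqref{eq:phi}.
\end{proof}

We next specify the obstacles to be compared.

\begin{definition}\label{def:adm}
A pair of obstacles $(\Omega_1,\Omega_2)$ is \emph{$R$-admissible} if one of the following holds:
\begin{itemize}
\item[(a)] both are connected, star-shaped about the same point $x_0$, and contained in $x_0+B_R$;
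\item[(b)] each is a finite union of convex domains whose diameters are at most $R$ and whose mutual distances exceed $R$.
\end{itemize}
\end{definition}

In particular, any two convex domains of diameter at most $R$ form an $R$-admissible pair. In case (b), the closure of a component of one obstacle meets the closure of at most one component of the other. Hence in both cases $\overline{\Omega_1}\cup\overline{\Omega_2}$ is a finite disjoint union of compact sets $K=\overline{D_1}\cup\overline{D_2}$ with the following properties. Each $D_j$ is a component of $\Omega_j$ or is empty. Both are star-shaped about a point $x_0$ and are contained in $x_0+B_R$. We call $(D_1,D_2)$ a \emph{cell}.

The complement of finitely many disjoint compact star-shaped sets is connected. Thus, if the two far-field patterns agree, Rellich's lemma \cite{CK} gives
\begin{equation}\label{eq:rellich}
\varphi_1=\varphi_2\quad\text{outside }\overline{\Omega_1}\cup\overline{\Omega_2}.
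\end{equation}
The equations \eqref{eq:LS} are invariant under translations. When considering a cell we therefore take $x_0=0$, and we write $u_j=e^{ikx\cdot d}\varphi_j$, $\chi_j=\chi_{D_j}$ and $\mu_j=\mu_{D_j}$.

\begin{lemma}\label{lem:cell}
Assume \eqref{eq:rellich}, and let $(D_1,D_2)$ be a cell with contrasts $V_1\ne0$ and $V_2$. Put $a=V_2/V_1$ and
\[
Y=\frac{\varphi_1-\varphi_2}{k^2V_1}\,\chi_K,\qquad g=\chi_1\varphi_1-a\chi_2\varphi_2,\qquad W=x\cdot\nabla Y-2Y,\qquad Z=e^{ikx\cdot d}W .
\]
Then $Y\in C^1(\R^n)$, and
\begin{equation}\label{eq:Y}
LY=-g,\qquad Y=\Phi_d*g,\qquad\int g\rmd x=0,\qquad\int(x\cdot d)\,g\rmd x=2ik\int Y\rmd x .
\end{equation}
Furthermore, $\Delta Z=u_1\mu_1-au_2\mu_2+e^{ikx\cdot d}e_0$, where
\begin{equation}\label{eq:e0}
e_0=a\chi_2\,x\cdot\nabla\varphi_2-\chi_1\,x\cdot\nabla\varphi_1-2ik\,d\cdot\nabla Y-k^2W .
\end{equation}
\end{lemma}

\begin{proof}
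By \eqref{eq:rellich}, the factor $\chi_K$ may be omitted in a neighbourhood of $K$. So $Y\in C^1$ and $LY=-g$. Since $Y$ has compact support, $Y=\Phi_d*g$. Testing $LY=-g$ against $1$ and $x\cdot d$ gives the last two identities in \eqref{eq:Y}.

The commutation relations $[\Delta,x\cdot\nabla]=2\Delta$ and $[d\cdot\nabla,x\cdot\nabla]=d\cdot\nabla$ yield
\[
LW=-x\cdot\nabla g-2ik\,d\cdot\nabla Y .
\]
It remains to use $x\cdot\nabla\chi_j=-\mu_j$ and $\Delta Z=e^{ikx\cdot d}(LW-k^2W)$.
\end{proof}

\section{Unique recovery of penetrable obstacles: known refractive index}\label{sec:3}

In this section $\eta=0$, and all obstacles have the same constant contrast $V\ne0$. We denote by $u_j^\infty$ the far-field pattern of $\Omega_j$ for one fixed pair $(k,d)$.

\begin{theorem}\label{th:known}
Let $(\Omega_1,\Omega_2)$ be $R$-admissible, and suppose that $|\Omega_1\cup\Omega_2|\le|B_\rho|$ with $0<\rho\le R$. If $n=3$, assume that
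\begin{equation}\label{eq:size}
k^2R\rho\,(1+|V|)\le\tfrac16 .
\end{equation}
If $n=2$, assume that $k^2R\rho\le c$, where $c>0$ depends only on an upper bound for $|V|$. Then $u_1^\infty=u_2^\infty$ implies $\Omega_1=\Omega_2$.
\end{theorem}

\begin{remark}
There is no restriction on $kR$ alone. The obstacles may be many wavelengths long if their volume is small. In case (b) of Definition~\ref{def:adm}, the number and the positions of the components are not known in advance.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:known}]
Fix a cell, and let $m=|D_1\setminus D_2|+|D_2\setminus D_1|$. It suffices to show that $m=0$. We use Lemma~\ref{lem:cell} with $a=1$ and Lemma~\ref{lem:forward} with $\beta=k^2|V|$. The size conditions ensure that $k\rho\le1$ and $\beta\alpha_0<1$.

The function $Y=\Phi_d*g$ is supported in $K$, so \eqref{eq:alpha} gives $\|Y\|_1\le\alpha_0\|g\|_1$ and $\|\nabla Y\|_1\le\alpha_1\|g\|_1$. On $D_1\cap D_2$ we have $g=k^2VY$, whence $\|g\|_1\le Am+\beta\|Y\|_1$. It follows that
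\begin{equation}\label{eq:Ybound}
\|Y\|_1\le A^2\alpha_0m,\qquad\|\nabla Y\|_1\le A^2\alpha_1m .
\end{equation}
On $D_1\cap D_2$, the first two terms of \eqref{eq:e0} add up to $-k^2V\,x\cdot\nabla Y$. Therefore
\begin{equation}\label{eq:e0bound}
\|e_0\|_1\le R\beta A\alpha_1m+(\beta R+k^2R+2k)\|\nabla Y\|_1+2k^2\|Y\|_1 .
\end{equation}
We apply Lemma~\ref{lem:novikov}(a) with $f_j=u_j$ and $\psi=1$. Since $|u_j|=|\varphi_j|$, the estimates \eqref{eq:phi} give
\[
\dv(x|u_j|)\ge n(2-A)-R\beta A\alpha_1 .
\]
If $m>0$, we conclude from \eqref{eq:Ybound} and \eqref{eq:e0bound} that
\begin{equation}\label{eq:final}
n(2-A)\le2R\beta A\alpha_1+A^2\big((\beta R+k^2R+2k)\alpha_1+2k^2\alpha_0\big).
\end{equation}

Let $n=3$. By \eqref{eq:size} and $\rho\le R$, we have $(\beta+k^2)R\rho\le1/6$, $k\rho<0.41$ and $\beta\alpha_0\le1/12$. Thus $A\le12/11$, and the left side of \eqref{eq:final} is at least $30/11>2.7$. The right side is at most
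\[
2\cdot\tfrac16\cdot\tfrac{12}{11}\cdot1.41+\tfrac{144}{121}\Big(\big(\tfrac16+0.82\big)\cdot1.41+\tfrac16\Big)<2.4,
\]
which is a contradiction. If $n=2$ and $k^2R\rho\to0$ with $V$ bounded, then $k\rho\to0$. The left side of \eqref{eq:final} tends to $2$ and the right side tends to $0$. So \eqref{eq:final} fails when $c$ is small.
\end{proof}

By the isodiametric inequality, two convex domains of diameter at most $R$ have total volume at most $2|B_{R/2}|\le|B_R|$. Taking $\rho=R$, we obtain the statement announced in the introduction.

\begin{corollary}
Under the condition \eqref{eq:intro}, one far-field pattern determines a convex penetrable obstacle in $\R^3$ among all convex obstacles with contrast $V$ and diameter at most $R$.
\end{corollary}

The weight in Lemma~\ref{lem:novikov} allows us to replace smallness of the obstacles by closeness. This gives a result at an arbitrary frequency.

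\begin{theorem}\label{th:local}
Let $k>0$ be arbitrary. Let $\Omega_0$ be a Lipschitz domain that contains the origin and is star-shaped about it, and let $u_0$ be its total field. Assume that
\begin{itemize}
\item[(a)] $u_0$ has no zero on $\partial\Omega_0$;
\item[(b)] $k^2(1+V)$ is not a Dirichlet eigenvalue of $-\Delta$ in $\Omega_0$.
\end{itemize}
Then there is $\epsilon>0$ with the following property. If $\Omega_1,\Omega_2$ are star-shaped about the origin, satisfy $(1-\epsilon)\Omega_0\subset\Omega_j\subset(1+\epsilon)\Omega_0$, and have the same far-field pattern, then $\Omega_1=\Omega_2$.
\end{theorem}

\begin{remark}
Condition (a) is weaker than the admissibility condition on the total field in \cite{DCL}, and (b) always holds if $\im V>0$. No bound is imposed on the Lipschitz constants of $\partial\Omega_1$ and $\partial\Omega_2$. For convex obstacles, the theorem says that the far-field map is injective near $\Omega_0$ in the Hausdorff metric.
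\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Constants in this proof are independent of $\epsilon$, $\Omega_1$ and $\Omega_2$. Let $S$ be the symmetric difference of $\Omega_1$ and $\Omega_2$, and put $m=|S|$, $\chi_j=\chi_{\Omega_j}$ and $\Omega^\epsilon=(1+\epsilon)\Omega_0$. Every point of $S$ lies within distance $C\epsilon$ of both $\partial\Omega_0$ and $\partial\Omega^\epsilon$.

As $\epsilon\to0$, the integral operators in \eqref{eq:LS} for $\Omega_j$ converge in norm to that for $\Omega_0$. Hence $u_j\to u_0$ in $C^1_{\rm loc}(\R^n)$. By (a), for small $\epsilon$,
\begin{equation}\label{eq:S}
|x|^2|u_j|\ge c_0>0,\qquad|u_j|+|x||\nabla u_j|\le C_0\qquad\text{on }S .
\end{equation}
The function $U=(u_1-u_2)/(k^2V)$ vanishes outside $\overline{\Omega_1}\cup\overline{\Omega_2}$, by Rellich's lemma. It satisfies $\Delta U=-k^2U-\chi_1u_1+\chi_2u_2$, which can be rewritten as
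\[
\big(\Delta+k^2(1+V)\big)U=F,\qquad F=u_1\chi_{\Omega_2\setminus\Omega_1}-u_2\chi_{\Omega_1\setminus\Omega_2}.
\]

We first show that $U$ is small compared with $m$. For a measurable function $b$ with $|b|\le1$, let $h\in H_0^1(\Omega^\epsilon)$ solve $(\Delta+k^2(1+V))h=b$. By (b) and scaling, $h$ exists and is uniformly bounded in $L^2$ for small $\epsilon$. Since $n\le3$, the global estimates for the Dirichlet problem \cite[Theorems 8.16 and 8.29]{GT} show that $h$ is uniformly bounded in $C^\alpha(\overline{\Omega^\epsilon})$ for some $\alpha>0$. Thus $|h|\le C\epsilon^\alpha$ on $S$. Because $U\in H^1_0(\Omega^\epsilon)$, we have $\int Ub=\int Fh$. Therefore
\[
\|U\|_1\le C\epsilon^\alpha m,\qquad\|\Delta U\|_1\le Cm .
\]
The gradient of the kernel of $(s^{-2}-\Delta)^{-1}$ has $L^1$ norm $Cs$, so that $\|\nabla U\|_1\le C(s^{-1}\|U\|_1+s\|\Delta U\|_1)$ for every $s>0$. Choosing $s=\epsilon^{\alpha/2}$, we obtain
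\begin{equation}\label{eq:W11}
\|U\|_1+\|\nabla U\|_1\le C\epsilon^{\alpha/2}m .
\end{equation}

Now let $Z=x\cdot\nabla U-2U$. Then $\Delta Z=x\cdot\nabla\Delta U=u_1\mu_{\Omega_1}-u_2\mu_{\Omega_2}+e$, where
\[
e=-k^2x\cdot\nabla U-\chi_1\,x\cdot\nabla u_1+\chi_2\,x\cdot\nabla u_2,\qquad|e|\le C|\nabla U|+C_0\chi_S .
\]
Take $\psi=e^{\Lambda|x|^2}$ with $2\Lambda c_0=2C_0+1$. By \eqref{eq:S}, we have $\dv(x\psi|u_j|)\ge(C_0+1)\psi$ on $S$. Lemma~\ref{lem:novikov}(a) and \eqref{eq:W11} give
\[
m\le\int_S\psi\rmd x\le C\big(\|U\|_1+\|\nabla U\|_1\big)\le C\epsilon^{\alpha/2}m .
\]
Hence $m=0$ for small $\epsilon$.
\end{proof}

\section{Unique recovery of penetrable obstacles: unknown refractive index}\label{sec:4}

We still take $\eta=0$. The contrast $V_j$ of $\Omega_j$ is now unknown, and it may have a different constant value on each component.

\begin{theorem}\label{th:unknown}
For every $M\ge1$ there is $c=c(n,M)>0$ with the following property. Let $(\Omega_1,\Omega_2)$ be $R$-admissible with $kR\le c$, and suppose that for $j=1,2$,
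\begin{itemize}
\item[(a)] $\Omega_j$ has at most $M$ components, each containing a ball of radius $R/M$;
\item[(b)] $V_j$ is constant on each component, and $0<|V_j|\le M$.
\end{itemize}
If $u_1^\infty=u_2^\infty$ for one incident plane wave, then $\Omega_1=\Omega_2$ and $V_1=V_2$.
\end{theorem}

\begin{remark}
The choice of incident wave matters here. Let $n=3$, and replace the plane wave by $\sin(k|x|)/(k|x|)$. A small ball about the origin with real contrast then scatters a multiple of $e^{ik|x|}/|x|$, which is fixed by one real phase shift. This one number cannot determine both the radius and the contrast. In the proof below, the plane wave enters through the last identity in \eqref{eq:Y}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:unknown}]
By scaling we may assume that $R=1$ and that $k$ is small. Constants depend only on $n$ and $M$, and we put $\theta=k(1+|\log k|)$. Lemma~\ref{lem:forward} gives
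\begin{equation}\label{eq:phismall}
|\varphi_j-1|\le Ck\theta,\qquad|\nabla\varphi_j|\le Ck^2 .
\end{equation}
Fix a cell. If one of its members were empty, say $D_2$, then \eqref{eq:Y} would give $\int_{D_1}\varphi_1=0$, contrary to \eqref{eq:phismall}. So both are nonempty, and $C^{-1}\le|D_j|\le C$.

From now on $V_j$ denotes the contrast on $D_j$. By symmetry we may assume that $a=V_2/V_1$ satisfies $|a|\le1$. We use the notation of Lemma~\ref{lem:cell} and set
\[
b=\re a,\qquad\delta=|D_1\setminus D_2|+|D_2\setminus D_1|+|1-a| .
\]
We shall prove that $\delta\le C\theta\delta$, which implies the theorem.

\smallskip
\emph{Step 1: an additional moment.} By \eqref{eq:alpha} and Poincar\'e's inequality, $\|Y\|_1+\|\nabla Y\|_1\le C\|g\|_1$. Also
\[
g=(\chi_1-a\chi_2)\varphi_1+k^2V_2\chi_2Y .
\]
For small $k$ it follows that
\begin{equation}\label{eq:gapprox}
\|Y\|_1+\|\nabla Y\|_1\le C\delta,\qquad\|g-(\chi_1-a\chi_2)\|_1\le Ck\theta\delta .
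\end{equation}
Since $\int g=0$, we obtain
\begin{equation}\label{eq:mass}
\big||D_1|-a|D_2|\big|\le Ck\theta\delta .
\end{equation}
As $\delta\le C$, this yields $|\im a|\le Ck\theta\delta$ and $C^{-1}\le b\le1$. In particular $\|\im g\|_1\le Ck\theta\delta$. Taking the imaginary part of the last identity in \eqref{eq:Y} and dividing by $2k$, we arrive at
\begin{equation}\label{eq:moment}
\Big|\int\re Y\rmd x\Big|\le C\theta\delta .
\end{equation}

\smallskip
\emph{Step 2: the function $z=\re Z$ is almost nonpositive.} The first two terms of \eqref{eq:e0} add up to
\[
-(\chi_1-a\chi_2)\,x\cdot\nabla\varphi_1-k^2V_2\chi_2\,x\cdot\nabla Y .
\]
Hence $\|e_0\|_1\le Ck\delta$ by \eqref{eq:phismall} and \eqref{eq:gapprox}. Using also the bound for $\im a$ and $\|\mu_2\|=n|D_2|$, we can write
\[
\Delta z=f_1\mu_1-f_2\mu_2+e,\qquad f_1=\re u_1,\quad f_2=b\re u_2,\quad\|e\|\le Ck\delta .
\]
On $\overline{B_1}$ we have $|u_j-1|+|\nabla u_j|\le Ck$. Thus $f_1,f_2>0$ on $K$. Moreover $f_1\ge f_2$ on $\partial K$, because $u_1=u_2$ there and $b\le1$.

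Take $\psi=3-|x|^2$. On $B_1$ we have $\Delta\psi=-2n$ and $\dv(x\psi)\ge2$, and so $\dv(x\psi f_2)\ge b$ for small $k$. Lemma~\ref{lem:novikov}(b) gives
\begin{equation}\label{eq:onesided}
|D_1\setminus D_2|+\int z_+\rmd x\le Ck\delta .
\end{equation}

\smallskip
\emph{Step 3: conclusion.} We have $\|z-\re W\|_1\le Ck\delta$ and $\int W=-(n+2)\int Y$. So \eqref{eq:moment} shows that $|\int z|\le C\theta\delta$. Together with \eqref{eq:onesided}, this gives $\|\re W\|_1\le C\theta\delta$.

Let $y=\re Y$. Multiplying $\re W=x\cdot\nabla y-2y$ by the sign of $y$ and integrating, we find
\[
(n+2)\|y\|_1\le\|\re W\|_1\le C\theta\delta .
\]
By (a), there is $\zeta\in C_c^\infty(D_1)$ with $\zeta\ge0$, $\int\zeta=1$ and $\|\zeta\|_{C^2}\le C$. Testing $LY=-g$ against $\zeta$ and using \eqref{eq:gapprox}, we obtain
\[
1-b\le\int\zeta(\chi_1-b\chi_2)\rmd x\le-\int y\,\Delta\zeta\rmd x+Ck\delta\le C\theta\delta .
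\]
Hence $|1-a|\le C\theta\delta$. Finally, by \eqref{eq:mass} and \eqref{eq:onesided},
\[
|D_2\setminus D_1|=|D_2|-|D_1|+|D_1\setminus D_2|\le C\theta\delta .
\]
All three terms of $\delta$ are now bounded by $C\theta\delta$. So $\delta=0$ when $k$ is small.
\end{proof}

\section{Unique recovery results for conductive obstacles}\label{sec:5}

We now allow $\eta\ne0$. If $\sigma$ denotes surface measure on $\partial\Omega$, then \eqref{eq:model} reads
\begin{equation}\label{eq:cond}
\Delta u+k^2u=-u\,(k^2V\chi_\Omega+\eta\sigma),\qquad u=e^{ikx\cdot d}+\Phi*\big(u\,(k^2V\chi_\Omega+\eta\sigma)\big).
\end{equation}
In the transverse magnetic model of \cite[Section 4]{DCL}, the parameter $\eta$ describes a thin, highly conducting coating, and $\eta/(ik)$ is a positive constant proportional to its surface conductivity. We therefore take $|\eta|$ comparable to $k$. The surface term then dominates at low frequency. Accordingly, we apply Kato's inequality to $u_1-u_2$ itself, and the gain comes from the curvature of the boundaries.

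\begin{definition}
For $R>0$ and $M\ge1$, let $\mathcal K(R,M)$ be the class of bounded convex $C^2$ domains whose principal curvatures all lie in $[1/R,M/R]$.
\end{definition}

By Blaschke's rolling theorems \cite[Section 3.2]{Sch}, a domain in $\mathcal K(1,M)$ has diameter at most $2$, and its closure is the sum of a compact convex set and $\overline{B_{1/M}}$. In particular its surface area is bounded above and below in terms of $M$. Throughout this section, constants depend only on $n$ and $M$, and $\theta=k(1+|\log k|)$.

\begin{lemma}\label{lem:condforward}
Let $\Omega\in\mathcal K(1,M)$ with $0\in\overline\Omega$, and let $|V|\le M$ and $|\eta|\le Mk$. For small $k$, the total field is Lipschitz continuous and satisfies $|u-1|+|\nabla u|\le C\theta$ in $B_3$.
\end{lemma}

\begin{proof}
For the Laplacian, the single layer potential of a Lipschitz density on a $C^2$ surface is Lipschitz continuous \cite[Chapter 2]{CK2}, with a bound that is uniform over $\mathcal K(1,M)$. On bounded sets, the difference between $\Phi$ and the fundamental solution of $-\Delta$ has Lipschitz norm at most $C(1+|\log k|)$. Hence the integral operator in \eqref{eq:cond} has norm at most $C\theta$ on $C^{0,1}(\overline{B_3})$. The assertion follows from the Neumann series.
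\end{proof}

Let $\Omega_1,\Omega_2\in\mathcal K(1,M)$ with $0\in\overline{\Omega_1}\cap\overline{\Omega_2}$, so that both lie in $B_2$. For $\{j,l\}=\{1,2\}$, set
\[
\Gamma_j^{\rm out}=\partial\Omega_j\setminus\overline{\Omega_l},\qquad\Gamma_j^{\rm in}=\partial\Omega_j\cap\Omega_l,\qquad m_j=|\Omega_j\setminus\Omega_l|,\qquad t_j=\dist(\cdot,\Omega_j),
\]
and define
\[
T_j(w)=\int_{\Gamma_j^{\rm out}}w\rmd\sigma_j-\int_{\Gamma_l^{\rm in}}w\rmd\sigma_l .
\]
Thus $T_j$ compares the outer and inner faces of $\Omega_j\setminus\Omega_l$.

\begin{lemma}\label{lem:lens}
For every nonnegative Lipschitz function $w$ on $\overline{B_2}$,
\[
\int_{\Omega_j\setminus\Omega_l}\Big(\frac w3+\nabla t_l\cdot\nabla w\Big)\rmd x\le T_j(w)\le C\|w\|_{C^{0,1}}\,m_j .
\]
\end{lemma}

\begin{proof}
By strict convexity, the two boundaries have at most one common point with opposite normals. The divergence theorem for a difference of sets of finite perimeter \cite[Theorem 16.3]{Mag} therefore gives, for a Lipschitz vector field $X$,
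\[
\int_{\Omega_j\setminus\Omega_l}\dv(wX)\rmd x=\int_{\Gamma_j^{\rm out}}w\,X\cdot\nu_j\rmd\sigma_j-\int_{\Gamma_l^{\rm in}}w\,X\cdot\nu_l\rmd\sigma_l .
\]
For the lower bound, take $X=\nabla t_l$ outside $\Omega_l$. This is a unit field equal to $\nu_l$ on $\partial\Omega_l$. If $\kappa_i$ are the principal curvatures at the nearest boundary point, then $\Delta t_l=\sum_i\kappa_i/(1+\kappa_it_l)$. Since $t_l\le2$ in $B_2$,
\begin{equation}\label{eq:curv}
\tfrac13\le\Delta t_l\le2M\quad\text{in }B_2\setminus\overline{\Omega_l}.
\end{equation}
For the upper bound, write $\overline{\Omega_j}=P+\overline{B_{1/M}}$ with $P$ convex, and take $X=M(x-\pi(x))$, where $\pi$ is the nearest point projection onto $P$. This field has Lipschitz constant at most $2M$, satisfies $|X|\le1$ on $\overline{\Omega_j}$, and equals $\nu_j$ on $\partial\Omega_j$.
\end{proof}

\begin{theorem}\label{th:cond}
For every $M\ge1$ there is $c=c(n,M)>0$ with the following property. Let $\Omega_1,\Omega_2\in\mathcal K(R,M)$ with $kR\le c$. Suppose that the obstacles have the same constant contrast $V$, with $|V|\le M$, and constant surface parameters satisfying $k/M\le|\eta_j|\le Mk$. Assume that either
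\begin{itemize}
\item[(a)] $\eta_1=\eta_2$; or
\item[(b)] $\eta_j=i\gamma_j$ with $\gamma_j>0$, and $\re V\ge0$.
\end{itemize}
If $u_1^\infty=u_2^\infty$ for one incident plane wave, then $\Omega_1=\Omega_2$ and $\eta_1=\eta_2$.
\end{theorem}

\begin{remark}
Case (b) describes a known material, whose permittivity is at least that of the background, with a coating of unknown conductivity. It is the counterpart for smooth obstacles of the simultaneous recovery of a convex polygon and its surface parameter in \cite[Theorems 4.1 and 4.2]{DCL}. As there, the recovery of $\eta$ assumes that $V$ is known.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:cond}]
We scale so that $R=1$. The complement of $K=\overline{\Omega_1}\cup\overline{\Omega_2}$ is connected, so $U=u_1-u_2$ vanishes outside $K$. Write $\chi_j=\chi_{\Omega_j}$.

Suppose first that the two closures are disjoint, and place the origin in $\Omega_1$. Testing the equation for $\chi_1U$ against $e^{-ikx\cdot d}$ gives
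\[
\int e^{-ikx\cdot d}u_1\,(k^2V\chi_1\rmd x+\eta_1\rmd\sigma_1)=0 .
\]
By Lemma~\ref{lem:condforward}, this implies $|\eta_1|\le Ck^2$, which is false for small $k$. We may thus assume that $0\in\overline{\Omega_1}\cap\overline{\Omega_2}$.

By strict convexity, the sets $\Gamma_1^{\rm out}$, $\Gamma_2^{\rm out}$ and $\partial\Omega_1\cap\partial\Omega_2$ are contained in $\partial K$. Hence $U$ vanishes on them. Introduce the norm
\[
\|f\|_*=\int|f|\,(\mathrm{d}x+\mathrm{d}\sigma_1+\mathrm{d}\sigma_2).
\]
It follows from \eqref{eq:cond} that
\begin{equation}\label{eq:U}
\Delta U=-u_1(\eta_1\sigma_1-\eta_2\sigma_2)+e,\qquad e=-\eta_2U\sigma_2-k^2U-k^2V(\chi_1u_1-\chi_2u_2),
\end{equation}
and
\begin{equation}\label{eq:ebound}
\|e\|\le Ck\|U\|_*+Ck^2(m_1+m_2).
\end{equation}
We use the weight $\psi=1-\tau(t_1+t_2+|x|^2)$ with $\tau=1/100$. On $\overline{B_2}$ it satisfies
\[
0.9\le\psi\le1,\qquad|\nabla\psi|\le0.06,\qquad-\Delta\psi\ge\tau\,(\mathrm{d}x+\sigma_1+\sigma_2).
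\]
For small $k$, Lemmas~\ref{lem:condforward} and~\ref{lem:lens} show that
\begin{equation}\label{eq:T}
T_j(w)\ge m_j/5\qquad\text{for }w=\psi|u_1|,\quad w=\psi\re u_1\quad\text{and}\quad w=\re u_1 .
\end{equation}

\smallskip
\emph{Step 1: the shapes are controlled by the surface parameters.} Let $w=\psi|u_1|$. Applying \eqref{eq:kato} to \eqref{eq:U}, and discarding the nonnegative contribution of $\partial\Omega_1\cap\partial\Omega_2$, we get
\[
\tau\|U\|_*+\sum_{j=1}^2|\eta_j|\Big(\int_{\Gamma_j^{\rm out}}w\rmd\sigma_j-\int_{\Gamma_j^{\rm in}}w\rmd\sigma_j\Big)\le\|e\| .
\]
Put $\delta=|\eta_1-\eta_2|$. The sum differs from $|\eta_1|T_1(w)+|\eta_2|T_2(w)$ by at most $C\delta$. By \eqref{eq:ebound} and \eqref{eq:T}, the term $\|e\|$ can be absorbed for small $k$. We obtain
\begin{equation}\label{eq:step1}
\|U\|_*+k(m_1+m_2)\le C\delta,\qquad\|e\|\le Ck\delta .
\end{equation}
This proves the theorem in case (a). In case (b), it remains to show that $\delta=0$.

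\smallskip
\emph{Step 2: the function $y=\im U$ is almost nonnegative.} We may assume that $\gamma_1\ge\gamma_2$, so that $\delta=\gamma_1-\gamma_2$. With $w_0=\re u_1$, the imaginary part of \eqref{eq:U} is
\begin{equation}\label{eq:y}
-\Delta y=w_0(\gamma_1\sigma_1-\gamma_2\sigma_2)-\im e .
\end{equation}
We apply \eqref{eq:kato+} to $-y$. Away from the zero set of $y$, the negative part of $w_0(\gamma_1\sigma_1-\gamma_2\sigma_2)$ is carried by $\Gamma_2^{\rm in}$. Therefore
\[
\tau\|y_-\|_*+\gamma_1\int_{\Gamma_1^{\rm out}}\psi w_0\rmd\sigma_1-\gamma_2\int_{\Gamma_2^{\rm in}}\psi w_0\rmd\sigma_2\le\|e\| .
\]
The two surface terms add up to at least $\gamma_1T_1(\psi w_0)$. Hence \eqref{eq:T} and \eqref{eq:step1} give
\begin{equation}\label{eq:step2}
\|y_-\|_*\le Ck\delta,\qquad m_1\le C\delta .
\end{equation}

\smallskip
\emph{Step 3: the balance of energy.} On a large sphere $u_1=u_2$, so the flux of $\overline{u_2}\nabla u_1-u_1\nabla\overline{u_2}$ through it is purely imaginary. Let $p=u_1\overline{u_2}$. Taking the real part of Green's identity and using \eqref{eq:cond}, we find
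\[
\int\im p\,\big(\gamma_1\rmd\sigma_1+\gamma_2\rmd\sigma_2+k^2\im V\,(\chi_1+\chi_2)\rmd x\big)=k^2\re V\int(\chi_1-\chi_2)\re p\rmd x .
\]
Since $\re V\ge0$ and $\re p>0$ on $K$, the right side is at most $Ck^2m_1\le Ck^2\delta$. Moreover $\im p=\im(\overline{u_1}U)$, so that $|\im p-y|\le C\theta|U|$. In view of \eqref{eq:step1}, we conclude that
\[
\int y\,(\gamma_1\rmd\sigma_1+\gamma_2\rmd\sigma_2)\le Ck\theta\delta .
\]
Since the $\gamma_j$ are comparable to $k$, this and \eqref{eq:step2} yield
\begin{equation}\label{eq:step3}
\int|y|\,(\mathrm{d}\sigma_1+\mathrm{d}\sigma_2)\le C\theta\delta .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Let $h=1-e^{-2Mt_1}$, which vanishes on $\overline{\Omega_1}$. By \eqref{eq:curv}, in $B_2$ we have $\Delta h=2M\sigma_1+h_0$, where $h_0$ is a function with $-4M^2\le h_0\le0$. So \eqref{eq:step2} and \eqref{eq:step3} imply
\[
\int h\,\Delta y=\int y\,\Delta h\le C\theta\delta .
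\]
On the other hand, \eqref{eq:y}, \eqref{eq:step1} and Lemma~\ref{lem:lens} give
\[
\int h\,\Delta y\ge\frac{\gamma_2}2\,T_2(h)-Ck\delta\ge\gamma_2Me^{-4M}m_2-Ck\delta .
\]
Hence $km_2\le C\theta\delta$. Finally, we integrate \eqref{eq:y} over $\R^n$ and obtain
\[
\delta\int w_0\rmd\sigma_1=\gamma_2\big(T_2(w_0)-T_1(w_0)\big)+\Oh(k\delta)\le Ckm_2+Ck\delta\le C\theta\delta .
\]
Here we used \eqref{eq:T} and the upper bound in Lemma~\ref{lem:lens}. The left side is at least $C^{-1}\delta$, so $\delta=0$ for small $k$. By \eqref{eq:step1}, $\Omega_1=\Omega_2$.
\end{proof}

\end{document}
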